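# The Effros–Hahn problem beyond amenability

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let a second countable exact locally compact group act on a separable C\*-algebra. We prove that every primitive ideal of the reduced crossed product is induced from an irreducible tempered representation over a stabilizer. This extends the Gootman–Rosenberg–Sauvageot theorem from amenable groups to exact groups, and the conclusion fails for some action of every non-exact group. The theorem also holds for groupoids that are amenable at infinity. Finally, we disprove the conjecture of Echterhoff and Williams that every separable dynamical system has the Effros–Hahn induction property.

## 1. Introduction

We treat two settings together. In both, $G(z)$ denotes the isotropy group of $z\in Z$.

**(I)** A second countable locally compact group $G$ acts by $\alpha$ on a separable C\*-algebra $A$. Put $Z=\operatorname{Prim}A$, $B=A\rtimes G$ and $B(z)=A\rtimes G(z)$.

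**(II)** $G$ is a second countable locally compact Hausdorff groupoid with a Haar system. Put $Z=G^{(0)}$, $A=C_0(Z)$, $B=C^*(G)$ and $B(z)=C^*(G(z))$.

Let $B_r$ be the reduced algebra. A representation of $B$ or $B(z)$ is *tempered* if it factors through the corresponding reduced algebra. A representation $\tau$ of $B(z)$ induces a representation $\operatorname{Ind}\tau$ of $B$.

The Effros–Hahn problem [EH] asks whether every primitive ideal is induced in this way. For nonamenable $G$ the natural algebra to consider is $B_r$, because for a free action on a space all induced representations are tempered.

### Previous results

- Sauvageot [Sa] and Gootman–Rosenberg [GR] gave a positive answer in (I) for amenable $G$.
- Ionescu and Williams [IW1], building on Renault [R2], did so in (II) for amenable $G$. It suffices that the orbit equivalence relation be amenable for every quasi-invariant measure [IW1, Remark 2.2]. Nistor [N] treated groupoids with a finite stratification by amenable groupoids.
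- Sierakowski [Si] determined the ideals of $A\rtimes_rG$ for exact discrete groups acting essentially freely on $\widehat A$. See also [EL].
- For arbitrary étale groupoids, Christensen and Neshveyev [CN] proved that every proper ideal is *contained in* an induced primitive ideal, and they described the maximal ideals. They asked when ideals are determined by their isotropy fibers, proved that this holds in the amenable second countable Hausdorff case, and gave nonamenable counterexamples.
- The recent papers [HK, BK, Bo] relate simplicity of reduced algebras to isotropy groups.

### New results

Call $G$ *amenable at infinity* if it acts topologically amenably on a second countable locally compact Hausdorff space $Y$ whose anchor map to the unit space of $G$ is proper and surjective (cf. [AD2]).

For a group this means that $Y$ is compact and metrizable, and the property is equivalent to exactness [AD1; BCL, Theorem A]. Metrizability is obtained by passing to a factor of $Y$. Exact groups include the closed subgroups of connected Lie groups, the countable linear groups and the hyperbolic groups.

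A representation $\pi$ of $A$ is *homogeneous at* $z\in\operatorname{Prim}A$ if $\pi(z)=0$ and every ideal $I\not\subset z$ acts nondegenerately. Equivalently, every nonzero subrepresentation has kernel $z$. In (I), call a representation of $B(z)$ *admissible* if its $A$-part is homogeneous at $z$. In (II), every representation of $B(z)$ is admissible.

**Theorem A.** *Suppose that $G$ is exact in setting (I), or amenable at infinity in setting (II). Then the primitive ideals of $B_r$ are exactly the kernels of the representations $\operatorname{Ind}\tau$, where $z\in Z$ and $\tau$ is an irreducible, tempered, admissible representation of $B(z)$.*

Nothing further is assumed about the isotropy groups or the orbit relation. For groups, the hypothesis is optimal.

**Theorem B.** *Every non-exact second countable locally compact group $G$ acts freely on a compact metrizable space $X$ in such a way that $C(X)\rtimes_rG$ has a primitive ideal not induced from a stabilizer.*

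Echterhoff and Williams [EW] conjectured that every separable system has the *Effros–Hahn induction property*: if $P\in\operatorname{Prim}A$ and $J\in\operatorname{Prim}(A\rtimes G(P))$ restricts to $P$, then $\operatorname{Ind}J$ is primitive. This would allow homogeneity in Theorem A to be replaced by the condition $\ker(\tau|_A)=z$.

**Theorem C.** *The Echterhoff–Williams conjecture fails for an action of a countable locally finite group on a unital AF algebra.*

Theorem A also answers the question of Christensen and Neshveyev for a large nonamenable class.

**Corollary D.**

1. *If $G$ in (II) is étale and amenable at infinity, then the ideals of $C_r^*(G)$ are determined by their isotropy fibers. This covers every action of a countable exact group on a second countable locally compact Hausdorff space.*
2. *Let $G$ in (I) be exact. Suppose that $G$ acts freely on $\operatorname{Prim}A$, or that $A$ is commutative and every $C_r^*(G(z))$ is simple. Then every ideal of $A\rtimes_rG$ equals $I\rtimes_rG$ for an invariant ideal $I$ of $A$.*

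### Method

Like Nistor [N], we control the reduced algebra by representations induced from isotropy, with the necessary amenability supplied by auxiliary groupoids. In [N] these are the strata of $G$. Here we use the extension $G\ltimes Y$.

A tempered representation dilates to $G\ltimes Y$, but the dilation can introduce new representations of the isotropy groups. To avoid them, we make the approximately invariant means on $Y$ *exactly* invariant under isotropy, after pushing them down to the orbits in $Z$. They then commute with the isotropy representations, so they cannot enlarge the weak equivalence classes of those representations.

This step uses Day's convexity trick. It is a fibered version of a classical fact about amenable actions: for a normal subgroup $N$, the quotient $G/N$ acts amenably on the space of $N$-ergodic components of an amenable $G$-space.

## 2. Preliminaries

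Representations are nondegenerate and Hilbert spaces are separable. For σ-finite measures $a,b$, let $\sqrt{ab}$ be the measure with density $\sqrt{(da/dc)(db/dc)}$ with respect to any dominating measure $c$. Radon–Nikodym derivatives of Borel families of measures are always chosen jointly Borel.

### Measures

In (I), let $G_z=G$. In (II), let $G_z$ be the set of arrows with source $z$, and write $gz$ for the range of $g\in G_z$. Let $\lambda_z$ be the right invariant measure on $G_z$ obtained by inverting the left Haar measure or Haar system. Put
$$\Gamma=\{(g,z):g\in G_z\},\qquad \iota(g,z)=(g^{-1},gz).$$
For a probability measure $\mu$ on $Z$, let $m_\mu=\lambda_z(dg)\,\mu(dz)$. The measure $\mu$ is *quasi-invariant* if $m_\mu\sim\iota_*m_\mu$. In that case put $\widehat m_\mu=\sqrt{m_\mu\cdot\iota_*m_\mu}$.

Fix a Borel family of probability measures $\beta_z\sim\lambda_z$. Let $\kappa_z$ be the image of $\beta_z$ under $g\mapsto gz$. It is a quasi-invariant measure carried by the orbit $O_z$, and $\kappa_{gz}\sim\kappa_z$.

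The map $z\mapsto G(z)$ is Borel. By the Kuratowski–Ryll-Nardzewski selection theorem, we can fix Borel maps $h_j:Z\to G$ such that $\{h_j(z):j\ge1\}$ is a dense subset of $G(z)$ for every $z$.

### Covariant fields

A *covariant field* $H$ over an invariant Borel subset of $Z$ consists of Borel fields of Hilbert spaces $H_z$, representations $\pi_z$ of $A$ on $H_z$, and unitaries $V(g,z):H_z\to H_{gz}$, with
$$V(g'g,z)=V(g',gz)V(g,z)$$
everywhere. In (I) we require that $\pi_z$ be homogeneous at $z$ and that $V(g,z)\pi_z(a)=\pi_{gz}(\alpha_ga)V(g,z)$. In (II) we require $\pi_z(a)=a(z)1$.

The restriction of $V(\cdot,z)$ to $G(z)$ is a Borel homomorphism, so it is strongly continuous. Together with $\pi_z$ it defines an admissible representation $r_z$ of $B(z)$, the *isotropy representation*.

For $f\in C_c(G,A)$ in (I), or $f\in C_c(G)$ in (II), put respectively
$$T_f(g,z)=\Delta(g)^{1/2}\pi_{gz}(f(g))V(g,z),\qquad T_f(g,z)=f(g)V(g,z),$$
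where $\Delta$ is the modular function. Given a quasi-invariant $\mu$ carried by the base of the field, the usual integrated representation $L_{\mu,H}$ of $B$ on $L^2(\mu;H)$ is
$$\langle L_{\mu,H}(f)\xi,\xi'\rangle=\int_\Gamma\langle T_f(g,z)\xi(z),\xi'(gz)\rangle\,d\widehat m_\mu(g,z).\tag{1}$$
By Cauchy–Schwarz,
$$\int_\Gamma\|T_f(g,z)\|\,\|\xi(z)\|\,\|\xi'(gz)\|\,d\widehat m_\mu\le C_f\|\xi\|\|\xi'\|,\tag{2}$$
where $C_f$ depends only on $f$.

### Results used

None of the following requires amenability.

**(K1) Disintegration.** Every representation of $B$ is equivalent to some $L_{\mu,H}$. The diagonal algebra $L^\infty(Z,\mu)$ lies in the von Neumann algebra generated by $A$.

In (II) this is Renault's disintegration theorem [R1]; see [IW1, §2]. In (I) it is the equivariant form of Effros's ideal center decomposition [R2, Theorem 2.2; W, Appendix G and Chapter 9].

The latter is usually stated over a conull set $U$ that need not be invariant. To pass to an invariant set, take $U$ σ-compact in the regularized Polish topology of $Z$. Choose a Borel map $k:GU\to G$ with $k(z)z\in U$ and $k|_U=1$. Then use the spaces $H_{k(z)z}$, the representations $\pi_{k(z)z}\circ\alpha_{k(z)}$, and the unitaries $V(k(gz)gk(z)^{-1},k(z)z)$.

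**(K2) Mackey's model of induction.** We have $\operatorname{Ind}r_t\cong L_{\kappa_t,H}$. A closed $r_t$-invariant subspace $N_t$ defines a subfield $N_{gt}=V(g,t)N_t$ over $O_t$, and $L^2(\kappa_t;N)$ carries $\operatorname{Ind}(r_t|_{N_t})$. Induction preserves weak containment, direct integrals and temperedness. See [W, IW1, IW2].

**(K3) The Gootman–Rosenberg–Renault inclusion.** If $L_{\mu,H}$ is irreducible, then
$$\ker L_{\mu,H}\subset\ker\int^\oplus\operatorname{Ind}r_t\,d\mu(t).$$
See [GR], [R2, Theorem 3.3], and the accounts in [W, Chapter 9] and [IW1].

**(K4) Irreducibility.** If $\tau$ is an irreducible admissible representation of $B(z)$, then $\operatorname{Ind}\tau$ is irreducible. See [Sa; EW, Theorem 1.7] for (I), and [IW2] for (II).

We also need a standard way of removing null sets (cf. [Z, Appendix B]).

**Lemma 2.1.** *Let $\mathcal E$ be a standard Borel $G$-space fibered equivariantly over $Z$, and let $\mu$ be quasi-invariant. Let $b$ be a Borel section, defined almost everywhere, with $b(gz)=gb(z)$ for $m_\mu$-almost all $(g,z)$. Then $b$ agrees almost everywhere with an exactly equivariant Borel section over an invariant conull Borel set.*

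*Proof.* Let $Z_1$ be the set of $z$ for which $g\mapsto g^{-1}b(gz)$ is $\lambda_z$-almost everywhere defined and constant. Let $b'(z)$ be that constant. By Fubini, $Z_1$ is conull and $b'=b$ almost everywhere.

Embed $\mathcal E$ in $[0,1]$. Then constancy is the vanishing of a variance with respect to $\beta_z$, and $b'(z)$ is a mean. So $Z_1$ and $b'$ are Borel. Right invariance of $\lambda$ shows that $Z_1$ is invariant and $b'$ is equivariant. ∎

## 3. The norm inequality

The main step is a converse to (K3) for tempered representations.

**Theorem 3.1.** *Let $G$ be amenable at infinity and let $L$ be a tempered representation of $B$. Then $L\cong L_{\mu,H}$ for a covariant field whose isotropy representations $r_t$ are tempered and satisfy*
$$\|L(b)\|\le\operatorname*{ess\,sup}_{t\in(Z,\mu)}\|\operatorname{Ind}r_t(b)\|\qquad(b\in B).\tag{3}$$

The proof rests on the following lemma. It says that, asymptotically, averaging an almost invariant function does not depend on the measure used to average.

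**Lemma 3.2.** *Let a group $\Sigma$ act by nonsingular transformations on a standard probability space $(Y,\nu)$, and let $\nu'\sim\nu$ be another probability measure. Let $\mathcal W$ be the σ-algebra of Borel sets that are invariant modulo null sets under each element of $\Sigma$. Let $E,E'$ be the conditional expectations onto $\mathcal W$ for $\nu,\nu'$.*

*Let $(O,\kappa)$ be a standard probability space. Suppose that $u_n:Y\to L^1(\kappa)$ are measurable, that $\|u_n(y)\|_1\le1$, and that for each $h\in\Sigma$,*
$$\|u_n(hy)-u_n(y)\|_1\to0\quad\text{almost everywhere.}$$
*Then $Eu_n-E'u_n\to0$ weakly in $L^1(\nu\times\kappa)$.*

*Proof.* As functions on $Y\times O$, $Eu_n$ and $E'u_n$ are the conditional expectations of $u_n$ onto $\mathcal W\otimes\operatorname{Borel}(O)$, for $\nu\times\kappa$ and $\nu'\times\kappa$ respectively. It therefore suffices to test against bounded functions $F$ that are measurable for this σ-algebra.

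Put $\phi_n(y)=\int F(y,t)u_n(y,t)\,d\kappa(t)$. Then
$$\iint F\,(Eu_n-E'u_n)\,d\kappa\,d\nu=\int(E\phi_n-E'\phi_n)\,d\nu=\ell(\phi_n),$$
where
$$\ell(\phi)=\int\phi\,d\nu-\int\phi\;E'\!\left(\frac{d\nu}{d\nu'}\right)d\nu'.$$
The functional $\ell$ is weak\* continuous on $L^\infty(\nu)$ and vanishes on invariant functions.

For each $h$ we have $F(hy,t)=F(y,t)$ almost everywhere. Hence
$$|\phi_n(hy)-\phi_n(y)|\le\|F\|_\infty\|u_n(hy)-u_n(y)\|_1\to0$$
almost everywhere. Thus every weak\* cluster point of the bounded sequence $(\phi_n)$ is invariant. It follows that $\ell(\phi_n)\to0$. ∎

We now prove Theorem 3.1. Fix an amenable $G$-space $Y$ as in the definition of amenability at infinity. Let $Y_z=Y$ in (I), and let $Y_z$ be the fiber over $z$ in (II). Each $Y_z$ is compact.

### Step 1. Dilation

Let $D=(A\otimes C(Y))\rtimes_rG$ in (I), and $D=C_r^*(G\ltimes Y)$ in (II). The natural map $B_r\to D$ is injective and nondegenerate.

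In (II), this map is pullback of functions. It is isometric because the regular representation at $y\in Y_z$ restricts to the regular representation at $z$. It is nondegenerate because the functions $f(g)\phi(y)$ span a dense subspace of $C_c(G\ltimes Y)$ in the inductive limit topology.

By [Di, 2.10.2], there is a representation $\widetilde L$ of $D$ whose restriction to $B_r$ contains $L$. Let $q$ be the projection onto the space of $L$, and let $\rho$ be the associated representation of $C_0(Y)$. We do not assume that $q$ commutes with $\rho$.

Use (K1) to write $\widetilde L|_B=L_{\mu,K}$, with nonzero fibers $K_z$. Both $q$ and $\rho$ commute with the representation of $A$, so they are decomposable. We obtain projections $q_z$ and unital representations $\rho_z$ of $C(Y_z)$, all commuting with $\pi_z(A)$. For almost all $(g,z)$ they satisfy
$$q_{gz}V(g,z)=V(g,z)q_z,\qquad \rho_{gz}(\phi)V(g,z)=V(g,z)\rho_z(\phi\circ g).\tag{4}$$

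The first identity follows from (1), since $q$ commutes with every $\widetilde L(f)$. In (I), the second is the disintegrated covariance relation for $\rho$.

In (II), the density statement above extends (1) to $F\in C_c(G\ltimes Y)$, with kernel $V(g,z)\rho_z(F(g,\cdot))$. Apply this to $F(g,y)=\phi(gy)f(g)$, for which $\widetilde L(F)=\rho(\phi)\widetilde L(f)$. Varying $f,\xi,\xi'$ gives the second identity.

Apply Lemma 2.1 to the section $z\mapsto(q_z,\rho_z)$. After restricting to an invariant conull set, **(4) holds everywhere**. It extends to bounded Borel functions $\phi$.

Now $H_z=q_zK_z$ is a covariant field, possibly with some zero fibers, and $L\cong L_{\mu,H}$. Let $\sigma_z$ be the isotropy representation on $K_z$, so that $r_z=\sigma_z|_{H_z}$.

By (4), $\sigma_z$ extends to $(A\otimes C(Y_z))\rtimes G(z)$ in (I), and to $C(Y_z)\rtimes G(z)$ in (II). The action of $G(z)$ on $Y_z$ is amenable, because its groupoid is a closed subgroupoid of $G\ltimes Y$ [ADR, Proposition 5.1.1]. These crossed products therefore equal the reduced ones [AD1]. Hence $\sigma_z$ and $r_z$ are tempered.

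Choose Borel sections $v_i$ that are total in every $K_z$ and satisfy $\sum_i\|v_i(z)\|^2=1$. Define probability measures on $Y_z$ by
$$\nu_z(C)=\sum_i\langle\rho_z(1_C)v_i(z),v_i(z)\rangle.$$
Then $\nu_z(C)=0$ if and only if $\rho_z(1_C)=0$. By (4), $g_*\nu_z\sim\nu_{gz}$ for all $(g,z)$.

Let $\mathcal W_z$ be the σ-algebra of Borel subsets of $Y_z$ that are invariant modulo $\nu_z$ under each element of $G(z)$. By (4),
$$C\in\mathcal W_z\iff\rho_z(1_C)\in\sigma_z(B(z))'.\tag{5}$$
By strong continuity of $V(\cdot,z)$ on $G(z)$, it is enough to check invariance under the elements $h_j(z)$.

### Step 2. Means invariant under isotropy

An *orbit kernel* is a family of probability measures
$$\theta(z,y)=u(z,y,t)\,\kappa_z(dt)\qquad(y\in Y_z)$$
with $u$ Borel. Both $\theta(z,y)$ and $\theta(gz,gy)$ are measures on the orbit $O_z$, so we can compare them in total variation norm.

Amenability of $G\ltimes Y$ gives Borel families of probability measures $p_n^y\ll\lambda_z$ on $G_z$ such that $\|p_n^{gy}\cdot g-p_n^y\|\to0$ for all $g,y$ [ADR, §2.2]. Here $p\cdot g$ is the right translate of $p$. Let $\theta_n(z,y)$ be the image of $p_n^y$ under $k\mapsto kz$. These are orbit kernels, with densities $u_n$, and
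$$\|\theta_n(gz,gy)-\theta_n(z,y)\|\to0\quad\text{for all }g,z,y.\tag{6}$$

On $R=\{(z,t):t\in O_z\}$, put $\mu_R=\kappa_z(dt)\,\mu(dz)$.

**Proposition 3.3.** *There are orbit kernels $\bar\theta_n$, with densities $\bar u_n$, such that:*

(a) *for all $(z,t)$ in a $\mu_R$-conull Borel set, $\bar u_n(z,\cdot,t)$ is $\mathcal W_z$-measurable;*

(b) *$\|\bar\theta_n(gz,gy)-\bar\theta_n(z,y)\|\to0$ for $m_\mu$-almost all $(g,z)$ and $\nu_z$-almost all $y$.*

*Proof.* Let $E_z$ be the conditional expectation onto $\mathcal W_z$ for $\nu_z$, and put
$$\theta'_n(z,\cdot)=E_z\theta_n(z,\cdot).$$

We first check measurability in $z$. The range of $E_z$ in $L^2(\nu_z)$ is the common kernel of the bounded operators
$$\phi\longmapsto\min\Big(1,\frac{d(h_j(z)^{-1})_*\nu_z}{d\nu_z}\Big)^{1/2}\big(\phi\circ h_j(z)-\phi\big),\qquad j\ge1.$$
These form measurable fields, so $(E_z)$ is a measurable field. Apply $E_z\otimes1$ to the truncations $\min(u_n,k)$ and let $k\to\infty$. This gives a jointly Borel density for $\theta'_n$, valid for almost every $z$.

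On the null set of $(z,y)$ where this density does not integrate to $1$, replace it by the constant $1$. Then $\theta'_n$ is an orbit kernel satisfying (a). The set in (a) can be taken Borel because the condition can be tested with the $h_j$.

Now fix $(g,z)$ such that the formula for $\theta'_n$ is valid at both $z$ and $gz$ for all $n$. By quasi-invariance, almost every $(g,z)$ has this property. Put $\nu'=(g^{-1})_*\nu_{gz}$, which is equivalent to $\nu_z$. Let $E'$ be the conditional expectation onto $\mathcal W_z$ for $\nu'$.

Since $gG(z)g^{-1}=G(gz)$, the map $g$ carries $\mathcal W_z$ onto $\mathcal W_{gz}$. Hence $\theta'_n(gz,g\,\cdot)=E'[\theta_n(gz,g\,\cdot)]$, and
$$
\begin{aligned}
d_n(g,z)&:=\theta'_n(gz,g\,\cdot)-\theta'_n(z,\cdot)\\
&\;=E'\big[\theta_n(gz,g\,\cdot)-\theta_n(z,\cdot)\big]+(E'-E_z)\theta_n(z,\cdot).
\end{aligned}
$$
Taking densities with respect to $\kappa_z$, we regard these terms as elements of $L^1(\nu_z\times\kappa_z)$.

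The total variation norm of the first term is a function of $y$ bounded by $2$. Its $\nu'$-integral tends to zero by (6), so its $\nu_z$-integral also tends to zero. The second term tends weakly to zero by Lemma 3.2, whose hypothesis is (6) for elements of $G(z)$.

Thus $d_n(g,z)\to0$ weakly, and $\|d_n(g,z)\|_1\le2$. By dominated convergence, $d_n\to0$ weakly in $L^1$ of the probability measure
$$\beta_z(dg)\,\nu_z(dy)\,\kappa_z(dt)\,\mu(dz).$$
By Mazur's theorem, some sequence of convex combinations of the $d_n$ tends to zero in norm. The same convex combinations of the $\theta'_n$ are orbit kernels satisfying (a). A subsequence of them satisfies (b). ∎

### Step 3. An integral formula

Let $\mu'_R=\kappa_t(dz)\,\mu(dt)$ be the flip of $\mu_R$. The map $(g,z)\mapsto(z,gz)$ carries $\iota$ to the flip, and carries a measure equivalent to $m_\mu$ to $\mu_R$. Hence $\mu_R\sim\mu'_R$. Put $c=d\mu_R/d\mu'_R$.

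For a $\mu_R$-square-integrable section $\zeta(z,t)\in K_z$, put $\zeta^t(z)=c(z,t)^{1/2}\zeta(z,t)$. Then
$$\int\|\zeta^t\|^2_{L^2(\kappa_t;K)}\,d\mu(t)=\|\zeta\|^2.\tag{7}$$
We claim that, for two such sections,
$$
\begin{aligned}
&\int\langle\operatorname{Ind}\sigma_t(f)\zeta^t,\zeta'^{\,t}\rangle\,d\mu(t)\\
&\qquad=\int_\Gamma\int_{O_z}\langle T_f(g,z)\zeta(z,t),\zeta'(gz,t)\rangle\,d\sqrt{\kappa_z\kappa_{gz}}(t)\,d\widehat m_\mu(g,z).
\end{aligned}\tag{8}
$$

On the space of triples $(g,z,t)$ with $t\in O_z$, consider the measures
$$\mathfrak n=\lambda_z(dg)\,\mu_R(dz,dt),\qquad \mathfrak n'=\lambda_z(dg)\,\mu'_R(dz,dt).$$
Let $\iota$ act on the first two coordinates. Then $\mathfrak n=c(z,t)\mathfrak n'$ and $\iota_*\mathfrak n=c(gz,t)\,\iota_*\mathfrak n'$. Taking geometric means gives
$$\sqrt{\kappa_z\kappa_{gz}}(dt)\;\widehat m_\mu(dg,dz)=\sqrt{c(z,t)c(gz,t)}\;\widehat m_{\kappa_t}(dg,dz)\,\mu(dt).$$
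Now (8) follows from (1) and (K2). The integrals converge absolutely by (2) and (7).

### Step 4. Approximation of matrix coefficients

Put
$$K_z^0=\overline{\operatorname{span}}\;\sigma_z(B(z))'H_z.$$
This subspace is $\sigma_z$-invariant, and $\sigma_z|_{K_z^0}$ has the same kernel as $r_z$. The unitary $V(g,z)$ carries $H_z$ to $H_{gz}$ and conjugates the two commutants, so $V(g,z)K_z^0=K_{gz}^0$. By (K2),
$$\big\|\operatorname{Ind}\sigma_t(f)|_{L^2(\kappa_t;K^0)}\big\|=\|\operatorname{Ind}r_t(f)\|.\tag{9}$$

Let $\xi,\xi'\in L^2(\mu;H)$. Using the Borel functional calculus, define
$$\zeta_n(z,t)=\rho_z\big(\bar u_n(z,\cdot,t)^{1/2}\big)\xi(z),$$
and define $\zeta'_n$ from $\xi'$ in the same way. Since $\int\bar u_n(z,y,t)\,d\kappa_z(t)=1$, Tonelli's theorem shows that these vectors are defined for $\kappa_z$-almost all $t$. It also gives $\|\zeta_n\|=\|\xi\|$ and $\|\zeta'_n\|=\|\xi'\|$.

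By Proposition 3.3(a) and (5), we have $\zeta_n(z,t)\in K_z^0$ outside a $\mu_R$-null Borel set. Since $\mu_R\sim\mu'_R$, it follows that $\zeta_n^t\in L^2(\kappa_t;K^0)$ for almost every $t$.

Let $I_n$ be the common value of the two sides of (8) for $\zeta_n,\zeta'_n$. By (7) and (9),
$$|I_n|\le\operatorname*{ess\,sup}_t\|\operatorname{Ind}r_t(f)\|\;\|\xi\|\,\|\xi'\|.\tag{10}$$

To compute the limit of $I_n$, define a complex measure on $Y_z$ by
$$\omega_{g,z}(C)=\langle T_f(g,z)\rho_z(1_C)\xi(z),\xi'(gz)\rangle.$$
It is absolutely continuous with respect to $\nu_z$. Its total variation is at most $\|T_f(g,z)\|\|\xi(z)\|\|\xi'(gz)\|$.

By (4), $\rho_{gz}(\phi)T_f(g,z)=T_f(g,z)\rho_z(\phi\circ g)$. The inner integral on the right of (8) therefore equals $\int a_n(g,z,y)\,d\omega_{g,z}(y)$, where
$$a_n(g,z,y)=\int\sqrt{\bar u_n(z,y,t)\,\bar u_n(gz,gy,t)}\;d\sqrt{\kappa_z\kappa_{gz}}(t).$$
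For unbounded densities this follows by truncation and Fubini, because $0\le a_n\le1$.

The number $a_n$ is the total mass of the geometric mean of $\bar\theta_n(z,y)$ and $\bar\theta_n(gz,gy)$. A geometric mean dominates the minimum, so
$$0\le1-a_n(g,z,y)\le\tfrac12\|\bar\theta_n(gz,gy)-\bar\theta_n(z,y)\|.$$
Proposition 3.3(b), the bound (2) and dominated convergence now give
$$I_n\longrightarrow\int_\Gamma\omega_{g,z}(Y_z)\,d\widehat m_\mu=\langle L(f)\xi,\xi'\rangle.$$
Together with (10), this proves (3) for compactly supported $f$. The general case follows by density, and Theorem 3.1 is proved. ∎

## 4. Proofs of Theorem A and Corollary D

**Proof of Theorem A.** If $\tau$ is irreducible, tempered and admissible, then $\operatorname{Ind}\tau$ is irreducible and tempered by (K4) and (K2). So the listed ideals are primitive.

Conversely, let $L$ be an irreducible tempered representation of $B$, with kernel $\mathfrak p$. Write $L=L_{\mu,H}$ as in Theorem 3.1. Restrict $\mu$ to the invariant set where $H_t\ne0$ and renormalize it. By (K3) and separability,
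$$\operatorname{Ind}r_t(\mathfrak p)=0\quad\text{for almost every }t.\tag{11}$$
We extract a single irreducible inducing representation by a variant of the ergodicity argument of [Sa, IW1].

Fix $b\in B\setminus\mathfrak p$. Let $N_t(b)$ be the largest closed $r_t$-invariant subspace $N\subset H_t$ with $\operatorname{Ind}(r_t|_N)(b)=0$. By (K2), $V(g,t)N_t(b)=N_{gt}(b)$.

To see that this field is measurable, consider the isometries
$$j_t:L^2(\kappa_t;H)\to L^2(\beta_t)\otimes H_t,\qquad (j_t\xi)(g)=V(g,t)^{-1}\xi(gt).$$
For an invariant subspace $N$, the map $j_t$ intertwines the projections onto $L^2(\kappa_t;N)$ and $L^2(\beta_t)\otimes N$. Thus $j_t^*(L^2(\beta_t)\otimes N)=L^2(\kappa_t;N)$.

Choose a sequence $(\phi_k)$ in $C_c(G)$ that is total in every $L^2(\beta_t)$, and a dense sequence $(a_i)$ in $A$. The vectors $V(h_l(t),t)\pi_t(a_i)v$ span a dense subspace of the cyclic subspace generated by $v$. Hence $N_t(b)$ is the common kernel of the countably many measurable operator fields
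$$v\longmapsto\operatorname{Ind}r_t(b)\,j_t^*\big(\phi_k\otimes V(h_l(t),t)\pi_t(a_i)v\big).$$

It follows that $L^2(\mu;N(b))$ is a closed $L$-invariant subspace. If it were the whole space, then $\operatorname{Ind}r_t(b)=0$ almost everywhere, and (3) would give $L(b)=0$. By irreducibility,
$$N_t(b)=0\quad\text{for almost every }t.\tag{12}$$

The space $\operatorname{Prim}(B/\mathfrak p)$ is second countable. So there is a sequence $b_k\in B\setminus\mathfrak p$ such that every ideal strictly containing $\mathfrak p$ contains some $b_k$. Choose $t$ satisfying (11), and satisfying (12) for every $b_k$. Decompose $r_t=\int^\oplus\tau_s\,ds$ into irreducible representations.

For almost every $s$, the representation $\tau_s$ is tempered and $\operatorname{Ind}\tau_s(\mathfrak p)=0$. Almost every $\tau_s$ is also admissible, because homogeneity can be tested on the ideal $t$ and the ideals from a countable base of $\operatorname{Prim}A$.

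For each $k$, the set $\{s:\operatorname{Ind}\tau_s(b_k)=0\}$ is null, since otherwise it would give a nonzero subspace of $N_t(b_k)$. Therefore $\ker\operatorname{Ind}\tau_s=\mathfrak p$ for almost every $s$. ∎

**Proof of Corollary D.** (1) Let $I_x$ be the isotropy fiber of an ideal $I$ at $x$, that is, its image under the continuous extension of the restriction map $C_c(G)\to C_c(G(x))$. By [CN, §2], $I\subset\ker\operatorname{Ind}\tau$ if and only if $\tau(I_x)=0$. By Theorem A, the fibers therefore determine which primitive ideals contain $I$. Hence they determine $I$.

(2) Under either hypothesis, each $\tau$ in Theorem A is weakly equivalent to $\operatorname{Ind}_{\{1\}}^{G(z)}(\tau|_A)$. By induction in stages, every primitive ideal is the kernel of a regular representation $\operatorname{Ind}_{\{1\}}^G\pi$. Taking direct sums, the same is true of every ideal.

Such a kernel is the kernel of $A\rtimes_rG\to(A/I)\rtimes_rG$, where $I=\bigcap_g\alpha_g(\ker\pi)$. By exactness it equals $I\rtimes_rG$. ∎

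## 5. Proof of Theorem B

Let $C_{ub}(G)$ be the algebra of bounded continuous functions on which left translation is norm continuous. Since $G$ is not exact, [BCL, Theorem A] gives an element
$$b\in\ker\Big(C_{ub}(G)\rtimes_rG\to\big(C_{ub}(G)/C_0(G)\big)\rtimes_rG\Big),\qquad b\notin C_0(G)\rtimes_rG.$$

By Veech's theorem [V], $G$ acts freely on the spectrum of $C_{ub}(G)$. Given $g\ne1$, compactness yields finitely many $f_i\in C_{ub}(G)$ with $\max_i|f_i(gx)-f_i(x)|\ge1$ throughout this spectrum. By norm continuity, the same functions separate $x$ from $g'x$ for all $x$ and all $g'$ near $g$. Since $G\setminus\{1\}$ is Lindelöf, countably many functions witness freeness.

Choose a separable unital invariant C\*-subalgebra $C(X)\subset C_{ub}(G)$ that contains these functions and $C_0(G)$, and is large enough that $b\in C(X)\rtimes_rG$. Then $X$ is compact and metrizable, the action is free, and $G$ is an open invariant subset of $X$.

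Put $\partial X=X\setminus G$. Reduced crossed products preserve inclusions, so $b$ maps to zero in $C(\partial X)\rtimes_rG$.

Choose a primitive ideal $\mathfrak p\supset C_0(G)\rtimes_rG$ with $b\notin\mathfrak p$. Suppose that it is induced from a stabilizer. By freeness it is the kernel of the regular representation at some $x\in X$. This representation kills $C_0(G)$, so $x\in\partial X$. It then factors through $C(\partial X)\rtimes_rG$ and kills $b$, a contradiction. ∎

## 6. Proof of Theorem C

**The system.** Let $S=\{0,1,2,\dots\}$ and let $\Lambda$ be the group of finitely supported permutations of $S$. Let $N$ be the direct sum of copies of $\mathbb Z/2$ with generators $n_F$, indexed by the two-element subsets $F\subset S$. The group $G=N\rtimes\Lambda$ is countable and locally finite.

Let $C=\mathbb C1+\mathcal K(\ell^2)$, with character $\varepsilon$, and let $A=\bigotimes_{s\in S}C$. This is a unital AF algebra. Let $\Lambda$ permute the tensor factors and let $N$ act trivially.

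Fix a unit vector $\Omega\in\ell^2$. For finite $F\subset S$, put $H_F=\bigotimes_{s\notin F}(\ell^2,\Omega)$. Let $\pi_F$ be the representation of $A$ on $H_F$ that uses $\varepsilon$ at the sites in $F$ and the identity representation elsewhere.

Each $\pi_F$ is irreducible. It kills the compact operators at site $s$ exactly when $s\in F$, so the kernels of the $\pi_F$ are distinct. Put $P=\ker\pi_{\{0\}}$. Then $G(P)=N\rtimes\Lambda_0$, where $\Lambda_0$ is the stabilizer of $0$.

**An induced representation.** For $s\ne t$, let $H_{(s,t)}$ be a copy of $H_{\{s,t\}}$. Define a representation $L$ of $A\rtimes G$ on $\bigoplus_{s\ne t}H_{(s,t)}$, summed over ordered pairs, as follows:

- $A$ acts on $H_{(s,t)}$ by $\pi_{\{s,t\}}$;
- $\gamma\in\Lambda$ maps $H_{(s,t)}$ to $H_{(\gamma s,\gamma t)}$ by relabeling tensor factors;
- $n_F$ acts on $H_{(s,t)}$ by $-1$ if $F=\{s,t\}$, and by $1$ otherwise.

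The spaces $\mathcal H_s=\bigoplus_{t\ne s}H_{(s,t)}$ are $A$-invariant. The group $G$ permutes them transitively, and $G(P)$ is the stabilizer of $\mathcal H_0$. Thus $L=\operatorname{Ind}\tau$, where $\tau$ is the representation of $A\rtimes G(P)$ on $\mathcal H_0$.

The representations $\pi_{\{0,t\}}$ are irreducible and pairwise inequivalent, and $\Lambda_0$ permutes them transitively. Hence $\tau$ is irreducible.

Both $\pi_{\{0\}}$ and $\tau|_A=\bigoplus_{t\neq0}\pi_{\{0,t\}}$ factor through the quotient $\bigotimes_{s\ne0}C$ of $A$. Both are faithful on every finite subproduct of this quotient; for $\tau|_A$, choose $t$ outside the subproduct. So both are faithful on the quotient, and $\ker(\tau|_A)=P$. Thus $J=\ker\tau$ is primitive and restricts to $P$.

**The induced ideal is not prime.** Let $W$ be the unitary that exchanges the two copies $H_{(s,t)}$ and $H_{(t,s)}$ of each $H_{\{s,t\}}$. It commutes with $L$. Write $u_g$ for the canonical unitaries of $A\rtimes G$, and put
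$$x_\pm=\tfrac14\big(1-u_{n_{\{0,1\}}}\big)\big(1\pm u_{(0\,1)}\big).$$
The operator $Q=\frac12L(1-u_{n_{\{0,1\}}})$ is the projection onto $H_{(0,1)}\oplus H_{(1,0)}$. On this space the transposition $(0\,1)$ acts as $W$, since it fixes all the remaining sites. Hence
$$L(x_\pm)=\tfrac12Q(1\pm W)\ne0.$$
Since $W$ commutes with $L$ and $(1+W)(1-W)=0$, we have $L(x_+bx_-)=0$ for all $b\in A\rtimes G$. Thus $\operatorname{Ind}J=\ker L$ is not prime, and so it is not primitive. ∎

## References

[AD1] C. Anantharaman-Delaroche, *Amenability and exactness for dynamical systems and their C\*-algebras*, Trans. Amer. Math. Soc. 354 (2002).

[AD2] C. Anantharaman-Delaroche, *Groupoid exactness and the weak containment problem*, arXiv:1605.05117.

[ADR] C. Anantharaman-Delaroche and J. Renault, *Amenable Groupoids*, Monogr. Enseign. Math. 36, 2000.

[BCL] J. Brodzki, C. Cave and K. Li, *Exactness of locally compact groups*, Adv. Math. 312 (2017); arXiv:1603.01829.

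[BK] T. Bray and M. Kennedy, *Simplicity of reduced crossed products*, arXiv:2608.17025.

[Bo] P. Boldrini, *A characterization of simplicity of reduced groupoid C\*-algebras*, arXiv:2609.21553.

[CN] J. Christensen and S. Neshveyev, *Isotropy fibers of ideals in groupoid C\*-algebras*, Adv. Math. (2024); arXiv:2308.10768.

[Di] J. Dixmier, *C\*-Algebras*, North-Holland, 1977.

[EH] E. G. Effros and F. Hahn, *Locally compact transformation groups and C\*-algebras*, Mem. Amer. Math. Soc. 75 (1967).

[EL] S. Echterhoff and M. Laca, *The primitive ideal space of the C\*-algebra of the affine semigroup of algebraic integers*, arXiv:1201.5632.

[EW] S. Echterhoff and D. P. Williams, *Inducing primitive ideals*, Trans. Amer. Math. Soc. 360 (2008); arXiv:math/0601051.

[GR] E. C. Gootman and J. Rosenberg, *The structure of crossed product C\*-algebras: a proof of the generalized Effros–Hahn conjecture*, Invent. Math. 52 (1979).

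[HK] Y. Hartman and M. Kalantar, *Stabilizer subgroups and the simplicity of reduced crossed products*, arXiv:2605.22430.

[IW1] M. Ionescu and D. P. Williams, *The generalized Effros–Hahn conjecture for groupoids*, Indiana Univ. Math. J. 58 (2009); arXiv:0807.4683.

[IW2] M. Ionescu and D. P. Williams, *Irreducible representations of groupoid C\*-algebras*, Proc. Amer. Math. Soc. 137 (2009).

[N] V. Nistor, *Fredholm criteria for pseudodifferential operators and induced representations of groupoid algebras*, arXiv preprint, February 2016.

[R1] J. Renault, *Représentation des produits croisés d'algèbres de groupoïdes*, J. Operator Theory 18 (1987).

[R2] J. Renault, *The ideal structure of groupoid crossed product C\*-algebras*, J. Operator Theory 25 (1991).

[Sa] J.-L. Sauvageot, *Idéaux primitifs induits dans les produits croisés*, J. Funct. Anal. 32 (1979).

[Si] A. Sierakowski, *The ideal structure of reduced crossed products*, Münster J. Math. 3 (2010); arXiv:0804.3772.

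[V] W. A. Veech, *Topological dynamics*, Bull. Amer. Math. Soc. 83 (1977).

[W] D. P. Williams, *Crossed Products of C\*-Algebras*, Math. Surveys Monogr. 134, Amer. Math. Soc., 2007.

[Z] R. J. Zimmer, *Ergodic Theory and Semisimple Groups*, Birkhäuser, 1984.
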